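# Free associative algebras and free Lie algebras of characteristic zero are equationally Noetherian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over a field of characteristic zero, every system of equations in finitely many unknowns over a free associative algebra or a free Lie algebra is equivalent to a finite subsystem. This answers, in characteristic zero, questions of Plotkin and of Kharlampovich and Myasnikov. The same holds for free skew fields, Weyl algebras, enveloping algebras of finite-dimensional Lie algebras, and free pro-$p$ groups of finite rank. The main tool is an extension of the Ritt–Raudenbush basis theorem to formal power series of differential polynomials.

## 1. Introduction

An algebra or group $A$ is *equationally Noetherian* if, for every $n$, every system of equations in $n$ unknowns with coefficients in $A$ has the same solutions in $A^n$ as some finite subsystem. In algebraic geometry over $A$, this property plays the role of Hilbert's basis theorem [DMR].

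Free groups and free monoids are equationally Noetherian, by theorems of Guba [G] and Albert–Lawrence [AL]. Guba's proof uses a faithful matrix representation. Free associative and free Lie algebras of rank at least two have no faithful representation by matrices over a commutative ring, because they satisfy no nontrivial identity.

Plotkin asked whether these algebras are equationally Noetherian for coefficient-free systems, and whether they have the weaker property of being logically Noetherian [P, Problems 2–5]. He expected a negative answer to the first question for both kinds of algebra. The associative question is also Problem 1 of Kharlampovich and Myasnikov [KM, §10]. Both questions appear in [Sh], together with the one for free anticommutative algebras.

### Previous results

Finite-dimensional algebras, algebras of generic matrices, and finitely generated metabelian Lie algebras are equationally Noetherian; see [MMU] and its references. Mikhalev, Mustafa and Umirbaev [MMU] used the Ritt–Raudenbush theorem to prove the property, in characteristic zero, for the Witt, left-symmetric Witt and symplectic Poisson algebras, and for the free algebras of the varieties they generate. All these algebras satisfy nontrivial identities.

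Over free Lie algebras, solution sets of one-variable systems and bounded algebraic sets have been described; see the survey [Ka]. Over free associative algebras, Sela has studied monomial equations in one variable and has begun a structure theory of solution sets, partly with Atkarskaya [S1, S2]. Melesheva [Me] proved that standard linear pro-$p$ groups are equationally Noetherian, and deduced the same for free nilpotent and free metabelian pro-$p$ groups.

### New results

Write $k\langle Z\rangle$ for the free associative algebra on a set $Z$, and $k\langle\langle Z\rangle\rangle$ for the product of its homogeneous components.

**Theorem A.** *Let $k$ be a field of characteristic zero and $Z$ any set. The following are equationally Noetherian.*

1. *The free associative algebra $k\langle Z\rangle$, the free Lie $k$-algebra on $Z$, the algebra $k\langle\langle Z\rangle\rangle$, and the group $k$-algebra of the free group on $Z$.*
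2. *The free nonassociative $k$-algebra on $Z$, and its commutative and anticommutative versions.*
3. *The free skew field on $Z$ over $k$.*
4. *The Weyl algebras $A_r(k)$, the enveloping algebras of finite-dimensional Lie $k$-algebras, and the skew fields of fractions of these algebras.*
5. *Free pro-$p$ groups of finite rank, for every prime $p$, even when arbitrary pro-$p$ words are allowed as equations.*
6. *The group of formal diffeomorphisms of $(k^m,0)$ tangent to the identity.*

In particular, every algebraic set over these structures is a finite union of irreducible ones. Also, every sequence of surjections $A_1\to A_2\to\cdots$ of finitely generated residually free associative or Lie $k$-algebras consists eventually of isomorphisms, since the defining ideal of such an algebra is determined by its set of zeros.

Theorem A follows from a new basis theorem in differential algebra. Let $K$ be a field of characteristic zero with commuting derivations $\partial_1,\dots,\partial_m$. Extend them coefficientwise to $K((h))$, and let $v$ be the $h$-adic valuation. Let $K\{Y\}$ be the ring of differential polynomials in $Y=(Y_1,\dots,Y_n)$. A series $f=\sum_j h^jf_j\in K\{Y\}[[h]]$ has a value
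$$f(a)=\sum_j h^jf_j(a)\in K[[h]]$$
at each $a\in K[[h]]^n$. No bound is imposed on the orders or degrees of the $f_j$.

**Theorem B.** *Every nonempty set $S\subseteq K\{Y\}[[h]]$ has a finite subset $S_0$ such that*
$$\min_{f\in S}v(f(a))=\min_{f\in S_0}v(f(a))\qquad\text{for all }a\in K[[h]]^n .$$
*In particular, $S$ and $S_0$ have the same zeros in $K[[h]]^n$.*

The classical theorem does not apply directly here, because expanding $a$ in powers of $h$ introduces infinitely many differential unknowns.

A *formal bidifferential operation* on $K((h))^r$ is an operation $\sum_{j\ge0}h^j\mu_j$, where each $\mu_j:K^r\times K^r\to K^r$ is a bidifferential operator with coefficients in $K$, extended to Laurent series.

**Theorem C.** *Let $k$ be a subfield of the constants of $K$. Equipped with any formal bidifferential operations, $K((h))^r$ is an equationally Noetherian $k$-algebra.*

The representations of [MMU] use operations independent of $h$. Infinite series allow us to include star products, and a single star product in two derivations contains the free associative algebra.

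We do not settle the questions for algebras of positive characteristic. Characteristic zero is used both in Theorem B and in the embedding of the free algebra.

### Method

We regard the elements of $S$ as functions on the set of points, and fix an ultrafilter on that set. We call a ring of functions *tame* if every nonempty subset attains its least valuation almost everywhere, and if this remains true after certain operations resembling blow-ups. The main step shows that tameness survives the adjunction of a function and all its derivatives. The proof is by induction on the number of derivations and on an order of vanishing.

Several classical ideas are used. The order is lowered by a maximal contact argument, as in local resolution of singularities [BM]. Roots are found by a differential Hensel argument, as in [Sc, ADH]. They are then described with one derivation fewer by putting their equation in Cauchy–Kovalevskaya form. The use of symbol algebras to study noncommutative equations goes back to Makar-Limanov [ML].

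## 2. Two facts from differential algebra

We use the following form of the Ritt–Raudenbush theorem [Ko, Chapter III].

**Basis theorem.** *For $K$ as above, every radical differential ideal of $K\{Y_1,\dots,Y_s\}$ is the radical of a finitely generated differential ideal.*

Let $K[\partial]$ be the ring of linear differential operators in $\partial_1,\dots,\partial_m$. It has the monomials in the $\partial_j$ as a $K$-basis, and it is a domain. Call $K$ *linearly surjective* if every nonzero $L\in K[\partial]$ maps $K$ onto $K$.

**Lemma 2.1.** *The differential field $K$ has a linearly surjective extension.*

*Proof.* Let $0\ne L\in K[\partial]$ and $b\in K$. In the differential polynomial ring $K\{y\}$, the subspace $K[\partial](Ly-b)$ consists of polynomials of degree at most one. It meets $K$ trivially, because $K[\partial]$ is a domain. The ideal it generates is therefore a differential ideal whose quotient is a polynomial ring over $K$. The equation $Ly=b$ has a solution in the fraction field of this quotient.

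By transfinite iteration we solve all such equations with coefficients in $K$. Repeat this construction countably many times and take the union. ∎

Theorem B for an extension of $K$ implies Theorem B for $K$. **In Sections 3–5 we therefore assume that $K$ is linearly surjective.**

## 3. Tame rings

### 3.1. Rings of functions

Let $\mathbb N=\{0,1,2,\dots\}$. Fix a set $I$ and an ultrafilter $\mathcal U$ on it. Members of $\mathcal U$ are called *large*, and "almost everywhere" (a.e.) means on a large set. Put
$$\mathcal O=K[[h]]^I=K^I[[h]].$$
We regard $K[[h]]$ as the subring of constant functions.

For $a\in\mathcal O$, let $\bar a\in K^I\subseteq\mathcal O$ be its coefficient of $h^0$, and let $v(a):I\to\mathbb N\cup\{\infty\}$ be its pointwise valuation. For nonempty $J\subseteq\mathcal O$, let $v(J)$ be the pointwise minimum of the $v(g)$ with $g\in J$. For $\gamma\in\mathbb N^I$, let $h^\gamma\in\mathcal O$ be the function $i\mapsto h^{\gamma(i)}$. It is not a zero divisor, and it is killed by every $\partial_j$. For large $E$, let $\mathcal N_E$ be the ideal of functions vanishing on $E$.

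An *$h$-ring* is a unital $K$-subalgebra $B\subseteq\mathcal O$ such that $\sum_{j\geq0}h^jb_j\in B$ for every sequence $b_j\in B$. The smallest $h$-ring containing a subset $W\subseteq\mathcal O$ is
$$\langle W\rangle=\Big\{\sum_{j\ge0}h^jp_j:\ p_j\in K[W]\Big\}.$$

Let $V$ be the $\mathbb Q$-vector space with basis $\partial_1,\dots,\partial_m$. It acts on $\mathcal O$ by commuting derivations. For a subspace $\Lambda\subseteq V$, put
$$\Theta_\Lambda a=\{\delta_1\cdots\delta_s a:\ s\ge0,\ \delta_j\in\Lambda\},\qquad B\langle a\rangle_\Lambda=\langle B,\Theta_\Lambda a\rangle .$$
If $B$ is stable under $\Lambda$, so is $B\langle a\rangle_\Lambda$.

### 3.2. Enlargements and tameness

Consider the following operations on $h$-rings.

- **(O1)** $B\mapsto\langle B,\Theta_Vc\rangle$, for $c\in K^I$.
- **(O2)** $B\mapsto\langle B,h^\gamma\rangle$, for $\gamma\in\mathbb N^I$.
- **(O3)** $B\mapsto\langle B,\{b\in\mathcal O:h^\gamma b\in B\}\rangle$, for $\gamma\in\mathbb N^I$.
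- **(O4)** $B\mapsto B+\mathcal N_E$, for large $E$.

For a fixed parameter $c$, $\gamma$ or $E$, each operation preserves inclusions. Each also preserves $\Lambda$-stability, for every $\Lambda\subseteq V$. An *enlargement* of $B$ is a ring obtained from $B$ by finitely many of these operations, possibly none.

**Definition.** An $h$-ring $B$ has the *minimum property* if every nonempty $J\subseteq B$ contains an element $g$ with $v(g)=v(J)$ a.e. It is *tame* if all its enlargements have the minimum property.

Thus the minimum property provides a single large set on which $v(g)\le v(g')$ for all $g'\in J$ simultaneously. Every enlargement of a tame ring is tame. Since the operations preserve inclusions, every $h$-ring contained in a tame ring is tame.

**Shrinking.** To *shrink $I$* means to replace it by a large subset $E$, and to restrict the ultrafilter and all functions to $E$.

Restriction is a bijection from the $h$-rings containing $\mathcal N_E$ to the $h$-rings on $E$. It respects the four operations and the minimum property. Hence
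$$B\text{ is tame}\iff B+\mathcal N_E\text{ is tame}\iff B|_E\text{ is tame}.$$
In particular, the full preimage of a tame ring on $E$ is tame. Each argument below shrinks $I$ only finitely many times.

**Lemma 3.1.** *Let $\mathcal C$ be a class of $h$-rings with the following properties.*

*(a) The result of applying (O1), (O2) or (O4) to a member of $\mathcal C$ is contained in a member of $\mathcal C$.*

*(b) For every $D\in\mathcal C$ and nonempty $J\subseteq D$, there is a large $E$ such that either $J\subseteq\mathcal N_E$, or there are $D'\in\mathcal C$, $g\in J$ and $\gamma\in\mathbb N^I$ with*
$$D\subseteq D'+\mathcal N_E,\qquad J\subseteq h^\gamma D'+\mathcal N_E,\qquad v(g)=\gamma\ \text{ on }E.$$

*Then every member of $\mathcal C$ is tame.*

*Proof.* By (b), the members of $\mathcal C$ have the minimum property. So it suffices to show that every enlargement of a member lies in a member. For this we need only extend (a) to (O3).

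Let $D\in\mathcal C$, $\gamma_0\in\mathbb N^I$ and $Q=\{b:h^{\gamma_0}b\in D\}$. Apply (b) to $J=h^{\gamma_0}Q$. In the first case, $\langle D,Q\rangle\subseteq D+\mathcal N_E$. In the second case, $\gamma=v(g)\ge\gamma_0$ on $E$. With $\gamma_1=\max(\gamma-\gamma_0,0)$ we get
$$\langle D,Q\rangle\subseteq\langle D',h^{\gamma_1}\rangle+\mathcal N_E.$$
In both cases (a) finishes the proof. ∎

We apply the lemma to two classes. In each, every member of the class formed on a large subset is the restriction of a member of the class formed on $I$. We may therefore shrink $I$ when verifying (b).

## 4. The ring of constant functions is tame

**Proposition 4.1.** *The $h$-ring $K[[h]]\subseteq\mathcal O$ is tame.*

*Proof.* Given $c_1,\dots,c_s\in K^I$ and $t_1,\dots,t_N\in h\mathcal O$ with $t_1=h$, put
$$R=K[\Theta_Vc_1,\dots,\Theta_Vc_s]\subseteq K^I.$$
Let $R[[t]]$ be the image of the evaluation homomorphism
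$$R[[T]]=R[[T_1,\dots,T_N]]\longrightarrow\mathcal O,\qquad T_j\mapsto t_j.$$
It is an $h$-ring, since $t_1=h$. Let $\mathcal C$ consist of all rings $R[[t]]+\mathcal N_E$ with $E$ large. This class contains $K[[h]]$.

Any $b\in\mathcal O$ can be adjoined while staying in $\mathcal C$: add $\bar b$ to the $c$'s and $b-\bar b$ to the $t$'s. Together with $\mathcal N_E+\mathcal N_{E'}=\mathcal N_{E\cap E'}$, this gives condition (a) of Lemma 3.1.

To prove (b), shrink $I$ so that $D=R[[t]]$, and let $J\subseteq D$ be nonempty.

*Step 1: we may assume that $R$ is a domain.* The differential polynomials over $K$ that vanish a.e. at $(c_1,\dots,c_s)$ form a prime differential ideal $\mathfrak p$. By the basis theorem, $\mathfrak p$ is the radical of the differential ideal generated by finitely many of them. Shrink $I$ so that these vanish everywhere. Then all elements of $\mathfrak p$ vanish everywhere, and $R\cong K\{Y_1,\dots,Y_s\}/\mathfrak p$.

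*Step 2: formal division.* Let $\mathfrak a\subseteq R[[T]]$ be the ideal generated by the preimage of $J$. If $\mathfrak a=0$, we are done. Otherwise, order the monomials in $T$ by total degree and then lexicographically. The *initial monomial* of a nonzero series is the least monomial occurring in it.

By Dickson's lemma there are nonzero $F_1,\dots,F_e\in\mathfrak a$ such that the initial monomial of every nonzero element of $\mathfrak a$ is divisible by that of some $F_j$. Let $\rho\neq0$ be the product of the initial coefficients of the $F_j$, and put
$$\mathfrak a'=\{\rho^{-j}F:\ j\ge0,\ F\in\mathfrak a\}\subseteq R[\rho^{-1}][[T]].$$
This is a module over $R[\rho^{-1}][T]$, and it has the same initial monomials as $\mathfrak a$. So we can cancel the initial term of any nonzero element of $\mathfrak a'$ by subtracting a term times some $F_j$, and the result lies in $\mathfrak a'$.

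When this is repeated, either we reach zero or the initial monomials increase strictly, in which case their degrees tend to infinity. Hence
$$\mathfrak a\subseteq\sum_j R[\rho^{-1}][[T]]\,F_j.$$

*Step 3.* Shrink $I$ so that $\rho$ is nowhere zero, and add $\rho^{-1}$ to the $c$'s. This gives $D_1\in\mathcal C$ containing $D$. Each $F_j$ is an $R[[T]]$-linear combination of finitely many preimages of elements of $J$. Therefore
$$J\subseteq D_1g_1+\dots+D_1g_q\qquad\text{for some }g_1,\dots,g_q\in J.$$

After shrinking and renumbering, $v(g_1)\le v(g_j)$ everywhere for all $j$, and $g_1$ is either zero or nowhere zero. If $g_1=0$, then $J=\{0\}$. Otherwise put $\gamma=v(g_1)$, and adjoin the elements $h^{-\gamma}g_j\in\mathcal O$ to $D_1$. The resulting $D'\in\mathcal C$ satisfies (b). ∎

## 5. Adjoining a function and its derivatives

**Proposition 5.1.** *Let $\Lambda\subseteq V$ be a subspace, $B$ a tame $\Lambda$-stable $h$-ring, and $a\in\mathcal O$. Then $B\langle a\rangle_\Lambda$ is tame.*

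We prove this by induction on $l=\dim\Lambda$, for all pairs $(I,\mathcal U)$ at once. **Throughout this section $\Lambda$ is fixed, and the proposition is assumed for subspaces of smaller dimension.** For $l=0$ this assumption is empty, and the argument below includes that case.

### 5.1. Series

Fix a basis $\delta_1,\dots,\delta_l$ of $\Lambda$. Introduce a variable $X_\theta$ for each commutative monomial $\theta$ in this basis, including $\theta=1$. We think of $X_\theta$ as the derivative $\theta X$ of a single unknown $X$.

For a finitely supported multi-index $\alpha=(\alpha_\theta)$, we use the usual notation $X^\alpha$, $|\alpha|$ and $\alpha!$. We write $f^{(\alpha)}$ for the corresponding partial derivative of $f$ **with respect to the variables $X_\theta$**.

For an $h$-ring $B$, let $\mathcal T(B)$ be the ring of series $\sum_{j\ge0}h^jP_j$, where each $P_j$ is a polynomial over $B$ in the $X_\theta$. It is a subring of $K^I[X_\theta:\theta][[h]]$. Equivalently, $\mathcal T(B)$ consists of the series $f=\sum_\alpha f_\alpha X^\alpha$ such that
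$$\text{all }f_\alpha\in B,\quad\text{and for each }N\in\mathbb N,\ \ f_\alpha\in h^NB\text{ for all but finitely many }\alpha. \tag{1}$$
We call the $f_\alpha$ the *coefficients* of $f$. The ring $\mathcal T(B)$ is closed under $f\mapsto f^{(\alpha)}$.

Substituting $X_\theta=\theta a$ defines $f(a)\in\mathcal O$, and
$$B\langle a\rangle_\Lambda=\{f(a):f\in\mathcal T(B)\}.$$
Derivations do not decrease $v$, so for all $a,c\in\mathcal O$,
$$v(f(a)-f(c))\ge v(a-c). \tag{2}$$

Suppose $B$ is $\Lambda$-stable and contains $c$ and $t=h^\gamma$. Substituting $\theta c+tX_\theta$ for $X_\theta$ gives
$$f(c+tX)=\sum_\alpha t^{|\alpha|}\,\frac{f^{(\alpha)}(c)}{\alpha!}\,X^\alpha\in\mathcal T(B). \tag{3}$$
Since the derivations kill $t$, the value of this series at $a'\in\mathcal O$ is $f(c+ta')$.

For $\mathcal J\subseteq\mathcal T(B)$ and $a\in\mathcal O$, define
$$\operatorname{ord}_a\mathcal J=\min\{|\alpha|:\ v(f^{(\alpha)}(a))=0\text{ a.e., for some }f\in\mathcal J\},$$
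where $\min\emptyset=\infty$. Shrinking $I$ does not change this number.

Suppose some coefficient of $f$ has valuation zero a.e. Only finitely many $\bar f_\alpha$ are nonzero, so we can choose such a coefficient $f_\alpha$ with $|\alpha|$ maximal. Then $f^{(\alpha)}(a)\equiv\alpha!f_\alpha\pmod h$ a.e. Thus, for every $a$,
$$\operatorname{ord}_a\{f\}\le\max\{|\alpha|:\ v(f_\alpha)=0\text{ a.e.}\}<\infty. \tag{4}$$

### 5.2. Dividing by the content

**Lemma 5.2.** *Let $B$ be tame and let $\mathcal J\subseteq\mathcal T(B)$ be nonempty. After shrinking $I$, either $\mathcal J=\{0\}$, or there are $\nu\in\mathbb N^I$ and an enlargement $B'$ of $B$ such that $h^{-\nu}\mathcal J\subseteq\mathcal T(B')$ and some member of $h^{-\nu}\mathcal J$ has a coefficient of valuation zero everywhere.*

*Proof.* Let $\nu$ be the pointwise minimum of the valuations of all coefficients of all members of $\mathcal J$. By the minimum property, we may shrink $I$ so that one coefficient has valuation $\nu$ everywhere. We may also assume that $\nu$ is everywhere infinite or everywhere finite. In the first case $\mathcal J=\{0\}$.

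In the second case we must check that division by $h^\nu$ preserves the convergence condition in (1). Put
$$H=\{b\in B:\ h^Nb\in h^\nu\mathcal O\text{ for some }N\in\mathbb N\}.$$
Choose $b_0\in H$ with $v(b_0)=v(H)$ on a large set $E$, and choose $e\in\mathbb N$ with $h^eb_0\in h^\nu\mathcal O$. Then $v(h^eb)\ge\nu$ on $E$ for all $b\in H$.

Restrict to $E$, and let $B'$ be obtained from $B|_E$ by (O3) with parameter $\nu$. It contains the restrictions of all $h^{-\nu}f_\alpha$ with $f\in\mathcal J$, and of all $h^{-\nu}h^eb$ with $b\in H$.

Fix $f\in\mathcal J$ and $N\ge e$. For all but finitely many $\alpha$ we have $f_\alpha=h^Nb$ with $b\in B$, and any such $b$ lies in $H$. On $E$,
$$h^{-\nu}f_\alpha=h^{N-e}\,(h^{-\nu}h^eb)\in h^{N-e}B'.$$
So $h^{-\nu}f$ satisfies (1) for $B'$. ∎

### 5.3. Simple roots generate tame rings

The next lemma is the only place where we use the induction hypothesis on $\dim\Lambda$.

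**Lemma 5.3.** *Let $B$ be tame and $\Lambda$-stable. Let $f\in\mathcal T(B)$ and $a\in\mathcal O$ satisfy $\operatorname{ord}_a\{f\}=1$. After shrinking $I$, there is $c\in\mathcal O$ such that*
$$f(c)=0,\qquad v(a-c)=v(f(a))\ge1,$$
*and $B\langle c\rangle_\Lambda$ is tame.*

*Proof.* We may replace $B$ by an enlargement whenever convenient.

*Step 1: normal form.* Shrink $I$ so that $f(a)\in h\mathcal O$. Let $\lambda_\theta\in K^I$ be the reduction modulo $h$ of $(\partial f/\partial X_\theta)(a)$. Only finitely many $\lambda_\theta$ are nonzero. Shrink $I$ so that each is either zero or nowhere zero. By hypothesis they are not all zero. Put
$$L=\sum_\theta\lambda_\theta\theta,\qquad LX=\sum_\theta\lambda_\theta X_\theta.$$

Using (O1), assume that $B$ contains $\bar a$ and all the $\lambda_\theta$. By (2) and (3), we have $f(\bar a)\in h\mathcal O$, and all coefficients of
$$f(\bar a+hX)-f(\bar a)-hLX\in\mathcal T(B)$$
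lie in $h^2\mathcal O$. Enlarge $B$ by (O3) with $\gamma=2$. Division by the fixed power $h^2$ preserves the convergence condition in (1), so
$$f(\bar a+hX)=h\Phi(X),\qquad \Phi(X)=b+LX+hF(X),$$
with $b\in B$ and $F\in\mathcal T(B)$.

*Step 2: the root.* Write $a=\bar a+hu_0$, and work at a fixed point of $I$. For $y\in K[[h]]$, $w\in K$ and $s\ge0$,
$$\Phi(y+h^sw)\equiv\Phi(y)+h^sLw\pmod{h^{s+1}}.$$
At this point $L$ is a nonzero element of $K[\partial]$, so it is surjective on $K$. If $v(\Phi(y))=s<\infty$, we can therefore choose $w$ with $v(\Phi(y+h^sw))>s$. Starting from $u_0$, these corrections converge to a zero of $\Phi$.

Doing this at every point gives $u\in\mathcal O$ with $\Phi(u)=0$ and $v(u-u_0)\ge v(\Phi(u_0))$. The reverse inequality follows from (2). Hence $c=\bar a+hu$ satisfies $f(c)=0$ and $v(a-c)=v(f(a))$.

*Step 3: tameness.* Put $D=B\langle u\rangle_\Lambda$. It contains $B\langle c\rangle_\Lambda$, so it suffices to show that $D$ is tame. The equation $\Phi(u)=0$ gives
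$$Lu\in B+hD. \tag{5}$$
After one further enlargement of $B$, with $D$ redefined accordingly, we shall find a tame $h$-ring $C$ such that
$$B\subseteq C\subseteq D,\qquad u\in C+hD,\qquad C+hD\text{ is }\Lambda\text{-stable}. \tag{6}$$

This is enough. Indeed, the ring $C+hD$ then contains every polynomial in $B$ and $\Theta_\Lambda u$. Every element of $D$ is such a polynomial plus an element of $hD$. So $D=C+hD$. By iteration, every element of $D$ has the form $\sum_jh^jx_j$ with $x_j\in C$. Hence $D=C$, which is tame.

Let $r$ be the order of $L$. If $r=0$, then $L$ is a nowhere zero element of $K^I$. Adjoin its inverse to $B$ by (O1). By (5), the ring $C=B$ satisfies (6). This covers the case $l=0$.

Suppose now that $r\ge1$. The principal symbol
$$\sigma(\xi)=\sum_{\deg\theta=r}\lambda_\theta\,\xi^\theta,\qquad \xi=(\xi_1,\dots,\xi_l),$$
defines a nonzero homogeneous polynomial over the field $K^I/\mathcal U$. This field has characteristic zero, so there is a nonzero $\xi\in\mathbb Q^l$ with $\sigma(\xi)\ne0$ a.e. Shrink $I$ so that $\lambda=\sigma(\xi)$ is nowhere zero, and adjoin $\lambda^{-1}$ to $B$ by (O1).

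View $\xi$ as the linear form on $\Lambda$ with $\xi(\delta_j)=\xi_j$. Let $\Lambda'$ be its kernel, and choose $\varepsilon\in\Lambda$ with $\xi(\varepsilon)=1$. Since $\delta_j-\xi_j\varepsilon\in\Lambda'$, we have
$$L=\lambda\varepsilon^r+\sum_{j<r}M_j\varepsilon^j, \tag{7}$$
where the $M_j$ are differential operators in $\Lambda'$ with coefficients in $B$. Put
$$C=\big\langle B,\ \Theta_{\Lambda'}u,\ \Theta_{\Lambda'}\varepsilon u,\ \dots,\ \Theta_{\Lambda'}\varepsilon^{r-1}u\big\rangle.$$
Since $\dim\Lambda'=l-1$, applying the induction hypothesis $r$ times shows that $C$ is tame.

The ring $C+hD$ contains $u$ and is $\Lambda'$-stable. By (5) and (7) it contains $\varepsilon^ru$, and hence all of $\Theta_{\Lambda'}\varepsilon^ru$. The derivations commute and $\varepsilon B\subseteq B$, so $\varepsilon$ maps each displayed generator of $C$ into $C+hD$. Every element of $C+hD$ is a polynomial in these generators plus an element of $hD$. Therefore $C+hD$ is also $\varepsilon$-stable, and (6) holds. ∎

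### 5.4. Proof of Proposition 5.1

Let $\mathcal C$ be the class of all rings $B\langle a\rangle_\Lambda$, where $B$ is tame and $\Lambda$-stable and $a\in\mathcal O$. We verify the hypotheses of Lemma 3.1. For (a), apply the given operation to $B$ and keep $a$.

For (b), consider triples $(B,a,\mathcal J)$, where $B$ and $a$ are as above and $\emptyset\ne\mathcal J\subseteq\mathcal T(B)$. Every nonempty subset of $B\langle a\rangle_\Lambda$ has the form
$$\mathcal J(a)=\{g(a):g\in\mathcal J\}.$$
Call a second triple $(B',a',\mathcal J')$, defined after shrinking $I$, a *transform* of the first if
$$B\langle a\rangle_\Lambda\subseteq B'\langle a'\rangle_\Lambda\qquad\text{and}\qquad\mathcal J(a)=h^\nu\mathcal J'(a')\ \text{ for some }\nu\in\mathbb N^I.$$
A transform of a transform is a transform. Condition (b) follows if we can reach a transform with $\mathcal J'=\{0\}$ or $\operatorname{ord}_{a'}\mathcal J'=0$.

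By Lemma 5.2 and (4), we may assume that $d=\operatorname{ord}_a\mathcal J$ is finite. Suppose $d\ge1$. It suffices to find a transform with $\mathcal J'=\{0\}$ or with order less than $d$.

Choose $g_0\in\mathcal J$ and $\alpha$ with $|\alpha|=d$ such that, after shrinking, $v(g_0^{(\alpha)}(a))=0$ everywhere. Choose $\beta\le\alpha$ with $|\beta|=d-1$, and put
$$f=g_0^{(\beta)}.$$
By the minimality of $d$, we have $\operatorname{ord}_a\{f\}=1$. Let $c$ be given by Lemma 5.3. After shrinking, $a-c$ is either zero or nowhere zero.

If $a=c$, then $B_1=B\langle a\rangle_\Lambda$ is tame. Regard $\mathcal J(a)$ as a set of constant series in $\mathcal T(B_1)$. Lemma 5.2 then gives a transform that is zero or has order zero.

Otherwise put
$$\gamma=v(a-c)=v(f(a)),\qquad t=h^\gamma,\qquad a'=(a-c)/t.$$
Here $1\le\gamma<\infty$ everywhere. The ring $B_1=\langle B\langle c\rangle_\Lambda,t\rangle$ is tame and $\Lambda$-stable, and $B\langle a\rangle_\Lambda\subseteq B_1\langle a'\rangle_\Lambda$. Put
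$$\mathcal J_1=\{g(c+tX):g\in\mathcal J\}\subseteq\mathcal T(B_1),$$
so that $\mathcal J_1(a')=\mathcal J(a)$.

Since $c\equiv a\pmod h$, formulas (2) and (3) show that the coefficient of $X^\alpha$ in $g_0(c+tX)$ has valuation $d\gamma$. Lemma 5.2 therefore gives a transform $(B',a',\mathcal J')$ with
$$\mathcal J'=h^{-\nu}\mathcal J_1,\qquad\nu\le d\gamma.$$
After shrinking, one of the following two cases holds everywhere.

*Case 1: $\nu<d\gamma$.* By (3), in every member of $\mathcal J'$ the coefficients of monomials of degree at least $d$ have valuation at least $d\gamma-\nu>0$. By Lemma 5.2, some member of $\mathcal J'$ has a coefficient of valuation zero. So (4) gives $\operatorname{ord}_{a'}\mathcal J'<d$.

*Case 2: $\nu=d\gamma$.* The series $G=t^{-d}g_0(c+tX)$ belongs to $\mathcal J'$, and
$$G^{(\beta)}(a')=t^{-d}\,t^{d-1}\,g_0^{(\beta)}(a)=f(a)/t.$$
This has valuation zero. Hence $\operatorname{ord}_{a'}\mathcal J'\le|\beta|=d-1$.

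In both cases the order drops. This proves (b), and Lemma 3.1 completes the proof of Proposition 5.1. ∎

## 6. Proofs of Theorems B and C

*Proof of Theorem B.* By Lemma 2.1, assume that $K$ is linearly surjective. Take $I=K[[h]]^n$, and for $f\in S$ put
$$E_f=\{a\in I:\ v(f(a))\le v(g(a))\text{ for all }g\in S\}.$$
We must show that finitely many $E_f$ cover $I$. If not, their complements have the finite intersection property, so they all belong to some ultrafilter $\mathcal U$.

Let $y_1,\dots,y_n\in\mathcal O$ be the coordinate functions on $I$. Put $B_0=K[[h]]$ and $B_j=B_{j-1}\langle y_j\rangle_V$. These rings are $V$-stable, and they are tame by Propositions 4.1 and 5.1.

The ring $B_n$ contains the function $a\mapsto f(a)$ for every $f\in S$. By the minimum property, some $E_f$ is large. This contradicts the choice of $\mathcal U$. ∎

*Proof of Theorem C.* Write an equation in $n$ unknowns as $f=0$, where $f=\sum_{e=0}^df_e$ and $f_e$ is a sum of monomials with exactly $e$ occurrences of unknowns. After multiplying $f$ by a power of $h$, we may assume that all its coefficients lie in $K[[h]]^r$. Each $f_e$ is then given by an $r$-tuple of elements of $K\{Y\}[[h]]$, where $Y$ consists of $rn$ differential indeterminates.

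Introduce one more differential indeterminate $T$, the same for all equations. Using ordinary commutative multiplication by $T$, put
$$\widetilde f(Y,T)=\sum_{e=0}^d T^{d-e}f_e(Y).$$
For a point $a\in K((h))^{rn}$, choose $N$ such that $h^Na\in K[[h]]^{rn}$. Then
$$\widetilde f(h^Na,h^N)=h^{Nd}f(a).$$

Apply Theorem B to the components of the $\widetilde f$, as $f$ runs over a given system. The finite subset it provides comes from finitely many equations of the system. By the last formula, these equations imply all the others. ∎

## 7. Proof of Theorem A

Equational Noetherianity passes to subalgebras. More generally, it passes from an algebra $A$ to any subset of $A$ equipped with operations given by polynomials with coefficients in $A$. Indeed, each equation over the subset is then an equation over $A$.

### 7.1. A skew field of symbols

Let $K$ carry $2r$ commuting derivations $\partial_1,\dots,\partial_r,\eta_1,\dots,\eta_r$, all vanishing on the subfield $k$. Define the standard star product on $K((h))$ by
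$$a\star b=\sum_{\alpha\in\mathbb N^r}\frac{h^{|\alpha|}}{\alpha!}\,(\eta^\alpha a)(\partial^\alpha b).$$
It is associative. Both $(a\star b)\star c$ and $a\star(b\star c)$ are obtained by applying
$$\exp\Big(h\sum_j\big(\eta_j\otimes\partial_j\otimes1+\eta_j\otimes1\otimes\partial_j+1\otimes\eta_j\otimes\partial_j\big)\Big)$$
to $a\otimes b\otimes c$ and multiplying the three factors.

Write $\mathbb D(K)=(K((h)),\star)$. The element $h$ is central, and $a\star b\equiv ab\pmod h$ on $K[[h]]$. Geometric series then show that $\mathbb D(K)$ is a skew field. It is complete for the discrete valuation $v$. By Theorem C, **$\mathbb D(K)$ is equationally Noetherian.**

### 7.2. Embedding the free algebra

Take $r=1$. Let $R=k\{u_z:z\in Z\}$ be the differential polynomial ring in two commuting derivations $\partial,\eta$, and let $K$ be its fraction field. For $F\in k\langle Z\rangle$, write $F(u)$ for its value under $z\mapsto u_z$, computed with $\star$.

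**Lemma 7.1.** *The homomorphism*
$$\iota:k\langle\langle Z\rangle\rangle\to\mathbb D(K),\qquad\sum_dF_d\longmapsto\sum_dh^dF_d(u),$$
*where $F_d$ is homogeneous of degree $d$, is injective.*

*Proof.* Each coefficient of $F_d(u)\in R[[h]]$ is homogeneous of degree $d$ in the $u_z$ and their derivatives. So if $\iota(\sum F_d)=0$, then $F_d(u)=0$ for every $d$.

Give $k[x,p]$ the derivations $\partial=\partial/\partial x$ and $\eta=\partial/\partial p$. We may specialize the $u_z$ to arbitrary elements of this differential ring. Star products of polynomials are polynomial in $h$, so we may then set $h=1$. By the Leibniz rule, the map
$$\sum_j a_j(x)p^j\longmapsto\sum_j a_j(x)(d/dx)^j$$
identifies the resulting algebra with the Weyl algebra $A_1(k)$. Thus $F_d$ is a polynomial identity of $A_1(k)$.

We recall why this forces $F_d=0$. Let $Z_0$ be the finite set of letters occurring in $F_d$. Let $W$ be the quotient of $k\langle Z_0\rangle$ by the words of length greater than $d$. As a vector space, identify $W$ with the polynomials in $x$ of degree less than $\dim W$.

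Every linear operator on this space is the restriction of an element $\sum a_j(x)(d/dx)^j$ of $A_1(k)$. Indeed, since $j!\ne0$, we can choose the $a_j$ successively to give the required value on $x^j$. Realize the left multiplications by the letters of $Z_0$ in this way, and apply $F_d$ to the unit element of $W$. We obtain $F_d=0$. ∎

### 7.3. The six assertions

**(1)** By Lemma 7.1, $k\langle\langle Z\rangle\rangle$ and its subalgebra $k\langle Z\rangle$ are equationally Noetherian. By the Poincaré–Birkhoff–Witt theorem, the free Lie algebra is the Lie subalgebra of $k\langle Z\rangle$ generated by $Z$ under $[a,b]=ab-ba$. The group algebra of the free group embeds in $k\langle\langle Z\rangle\rangle$ by the Magnus map $z\mapsto1+z$ [F].

**(2)** Take a letter $s\notin Z$, and give $k\langle Z\cup\{s\}\rangle$ the polynomial operation $a\circ b=sab$. A bracketed word in $Z$ evaluates to its prefix notation, which determines it uniquely. Hence $Z$ generates a free nonassociative algebra under $\circ$.

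For the other two algebras, use $s(ab+ba)$ and $s(ab-ba)$. The free commutative algebra has a basis indexed by the nonplanar rooted binary trees with leaves labelled by $Z$. In the anticommutative case one keeps only the trees in which no vertex has two isomorphic branches. Each basis element maps to a nonzero linear combination of the prefix words of the planar forms of its tree. Different trees give disjoint sets of words, so both maps are injective.

**(3)** We use a theorem of Chiba [Ch], in the form given by Ferreira and Fornaroli [FF, Theorem 1.2]:

> *If a discretely valued skew field has infinite centre $C$ and is infinite-dimensional over $C$, then its completion contains the free skew field over $C$ on countably many generators.*

Take $\mathbb D(K)$ as in §7.2, with two letters. It is complete and its centre contains $k$. It is infinite-dimensional over its centre, because by Lemma 7.1 it satisfies no polynomial identity. So it contains the free skew field of countable rank over its centre, and hence the one over $k$ [Co, Theorem 6.4.6]. This proves (3) for countable $Z$.

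In general, a failure of equational Noetherianity is witnessed by equations $f_1,f_2,\dots$ and points $a_1,a_2,\dots$ with $f_i(a_j)=0$ for $i<j$ and $f_j(a_j)\ne0$. These data lie in the free skew field on a countable subset of $Z$. So the countable case suffices.

**(4)** Let $K_0$ be a field containing $k$, with commuting $k$-derivations $\partial_1,\dots,\partial_r$. Put $K=K_0(p_1,\dots,p_r)$, with $\partial_ip_j=0$ and $\eta_j=\partial/\partial p_j$. By the Leibniz rule,
$$\sum_\alpha e_\alpha\partial^\alpha\longmapsto\sum_\alpha e_\alpha\,h^{-|\alpha|}p^\alpha$$
embeds the ring of differential operators $K_0[\partial]$ in $\mathbb D(K)$.

Take $K_0=\operatorname{Frac}k[[x_1,\dots,x_r]]$. Then $K_0[\partial]$ contains $A_r(k)$. It also contains $U(\mathfrak g)$ for every $r$-dimensional Lie algebra $\mathfrak g$, as the algebra of left-invariant differential operators on the formal group of $\mathfrak g$. Both are Ore domains, so their embeddings in $\mathbb D(K)$ extend to their skew fields of fractions.

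**(5)** We first extend (1) to equations given by power series. Let $Z$ and $X=\{X_1,\dots,X_n\}$ be finite, and let $\mathfrak m\subseteq k\langle\langle Z\rangle\rangle$ be the ideal of series without constant term. Each $F=\sum_dF_d\in k\langle\langle Z\cup X\rangle\rangle$ can be evaluated at points $a\in\mathfrak m^n$. With $K$ as in §7.2, put
$$\widetilde F=\sum_dh^dF_d(u,Y)\in K\{Y\}[[h]],$$
where the products are computed with $\star$. Then $h^{-1}\iota(a)\in K[[h]]^n$ and
$$\iota(F(a))=\widetilde F\big(h^{-1}\iota(a)\big).$$
By Theorem B and Lemma 7.1, every set of such series has the same zeros in $\mathfrak m^n$ as a finite subset.

Now let $G$ be the free pro-$p$ group on $Z$. The map $z\mapsto1+z$ extends to a continuous embedding $M$ of $G$ into the group of series in $\mathbb Z_p\langle\langle Z\rangle\rangle$ with constant term $1$ [Se, Chapter I, §1.5]. An equation over $G$ is an element $w$ of the free pro-$p$ group on $Z\cup X$. For $g\in G^n$,
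$$M(w(g))=M(w)\big(M(g_1)-1,\dots,M(g_n)-1\big),$$
because both sides are continuous homomorphisms in $w$ that agree on the generators. Apply the preceding paragraph, with $k=\mathbb Q_p$, to the series $M(w)-1$.

**(6)** Let $K=k(x_1,\dots,x_m)$ with the usual partial derivatives. For a formal diffeomorphism $\varphi$ tangent to the identity, write
$$h^{-1}\varphi(hx)=x+hy_\varphi,\qquad y_\varphi\in K[[h]]^m.$$
The map $\varphi\mapsto y_\varphi$ is injective, and Taylor's formula gives
$$y_{\varphi\circ\psi}=y_\psi+\sum_{\alpha\in\mathbb N^m}\frac{h^{|\alpha|}}{\alpha!}\,y_\psi^{\alpha}\,\partial^\alpha y_\varphi .$$
Treat the inverses of the unknowns as additional unknowns. Each group equation then becomes $m$ equations of the kind covered by Theorem B. The resulting finite subsystem is equivalent to the whole system at all points, and in particular at those where the additional unknowns are the actual inverses. ∎
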